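\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}

\title{Actions on compact groups and ergodic universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An action of a countably infinite amenable group $\Ga$ on a compact metric
space is called universal if its invariant measures realise, up to
isomorphism, all free ergodic $\Ga$-systems of smaller entropy. We show that
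every action of $\Ga$ by automorphisms of a compact metrizable group is
universal, provided that $\Ga$ has no non-trivial finite normal subgroup. This
condition on $\Ga$ is necessary. No expansiveness or specification is assumed,
and the compact group need not be abelian. We also show that the realising
measures can be given full support precisely when the action has completely
positive entropy. As a consequence, every positive number below the topological
entropy is the entropy of an invariant Bernoulli measure.
\end{abstract}

\section{Introduction}

Let $\Ga$ be a countably infinite amenable group. A {\it $\Ga$-system} $(Y,\nu)$
is a measure preserving action of $\Ga$ on a standard probability space, and
$h(\nu)$ denotes its entropy. Suppose that $\Ga$ also acts by homeomorphisms on
a compact metrizable space $X$, with topological entropy $h(X)$. We say that
$(Y,\nu)$ {\it embeds} in $X$ if it is isomorphic to $(X,\mu)$ for some
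invariant Borel probability measure $\mu$. The action on $X$ is {\it universal}
if every free ergodic $\Ga$-system with $h(\nu)<h(X)$ embeds in $X$. When
$h(X)=\infty$ we require this for $h(\nu)=\infty$ as well. The action is
{\it fully universal} if $\mu$ can always be chosen with full support.

We are concerned with the case where $X$ is a compact group and $\Ga$ acts by
continuous automorphisms. The normalized Haar measure $m$ is then invariant. The
action has {\it completely positive entropy} (CPE) if all non-trivial factors of
$(X,m)$ have positive entropy.

Krieger's generator theorem \cite{Kr} says that full shifts over $\Z$ are
universal; see \cite{DP} and \cite{Se} for other groups. Lind and Thouvenot
\cite{LT} proved universality of hyperbolic toral automorphisms and asked about
the non-hyperbolic ones. Quas and Soo \cite{QS} answered that question by means
of a weak specification property. Burguet \cite{Bu} and Chandgotia and
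Meyerovitch \cite{CM} showed that such a property suffices by itself, and
\cite{CM} also treats $\Z^d$-actions. By \cite{Da}, this covers ergodic
automorphisms of compact abelian groups.

These proofs begin by joining prescribed pieces of orbits. For actions of larger
groups by automorphisms, the usual way to do this uses summable homoclinic
points. They are available for expansive CPE actions of $\Z^d$, and of
polycyclic-by-finite groups, on compact abelian groups (cf.\ \cite{LS},
\cite{CL}), and for actions defined by atoral polynomials (cf.\ \cite{LSV}). Many
actions of positive entropy have no non-trivial point of this kind. As far as we
know, the universality problem for actions by automorphisms has remained open
even for $\Ga=\Z^2$ and $X$ abelian.

Here we show that {\it if $\Ga$ has no non-trivial finite normal subgroup, then
every action of $\Ga$ by automorphisms of a compact metrizable group is
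universal}. This includes all torsion-free amenable groups, and the statement is
false for every $\Ga$ that has such a subgroup. We embed one ergodic system at a
time. The simultaneous, or almost Borel, embeddings of \cite{Bu} and \cite{CM}
are not considered.

A related construction appears in the work of Raja and Shah \cite{RS} on distality and limits
of convolution powers. Given a non-distal automorphism of a compact group, they
pass to an ergodic subquotient and find elements that are contracted to the
identity. Products of independent translates of such elements then give limit
measures that are not invariant Haar measures. We also construct measures from
elements that are close to the identity away from a given part of $\Ga$. The
structure theory that supplies these elements in \cite{RS} is not available for
general $\Ga$, and ours come from Austin's weak Pinsker theorem \cite{Au}.
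It expresses a Haar distributed point as $\theta(\om,z)$, where $\om$ is an
i.i.d.\ process and $z$ has small entropy. If $\om'$ is obtained by redrawing
$\om$ on a subset of $\Ga$, then $\theta(\om',z)\theta(\om,z)^{-1}$ is close to
the identity, in probability, away from that subset. The main point of the paper
is that pieces of such points can be joined, and that the result is again such a
point. This restricted form of specification is enough for the category method
of Burton and Rothstein \cite{BR}, which was also used in \cite{QS}.

Section 2 contains notation, the results that we quote, and three lemmas. In
Section 3 we introduce pliable measures and show how to join their orbits. In
Section 4 we construct codes. In Section 5 we prove the main theorem, treat full
support, and give some consequences and an example.

\section{Preliminaries}

Throughout, $\Ga$ acts by automorphisms on a compact metrizable group $X$, and
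$\rho\le1$ is a compatible metric on $X$ that is invariant under left and right
translations. The identity of $\Ga$ is $e$. A F\o lner sequence satisfies
$|F_n\ga\,\triangle\,F_n|=o(|F_n|)$ for all $\ga\in\Ga$. For a finite partition
$P$, we write $P(x)$ for the atom containing $x$. The {\it $P$-name} of $x$ on
$F\subset\Ga$ is $(P(\ga^{-1}x))_{\ga\in F}$.

A {\it stationary} random variable is an equivariant measurable map from a
$\Ga$-system, not necessarily ergodic, to a standard Borel $\Ga$-space. Here
$\Ga$ acts on its subsets by left translation, and on processes by
$(g\om)_\ga=\om_{g^{-1}\ga}$. Variables that occur together are defined on a
common system. We enlarge that system freely by drawing new variables from
equivariant conditional laws. We write $h(\xi)$ and $h(\xi\mid\zeta)$ for the
entropy and the relative entropy of the factors generated. For a stationary array
$M(\ga,\ga')\ge0$ we have the {\it mass transport} identity
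$\E\sum_\ga M(e,\ga)=\E\sum_\ga M(\ga,e)$.

We use the basic entropy theory of amenable groups (cf.\ \cite{KL}, \cite{GTW}).
This includes the Shannon--McMillan theorem along any F\o lner sequence
\cite{Ki}, and the existence of finite generators for free ergodic systems of
finite entropy \cite{DP}, \cite{Se}. We also need the following results.

\begin{enumerate}
\item[(A)] The entropy of $(X,m)$ is $h(X)$ \cite{De}. If $N$ is a closed normal
invariant subgroup, then $h(X)=h(N)+h(X/N)$ \cite{Li}.

\item[(B)] For every $\eps>0$, a free ergodic $\Ga$-system is isomorphic to the
product of a Bernoulli shift $(S^\Ga,\sigma^\Ga)$ and a system of entropy less
than $\eps$. This is the amenable group version of the weak Pinsker theorem,
proved in \cite{Au}.

\item[(C)] For every $\eps>0$ there is an integer $l$ with the following
property. Any F\o lner sequence has members $F_1,\dots,F_l$, arbitrarily far
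along, such that every free $\Ga$-system carries a stationary set of {\it chosen}
pairs $(c,i)\in\Ga\times\{1,\dots,l\}$ with $\E|n(e)-1|<\eps$. Here $n(\ga)$ is
the number of chosen pairs with $\ga\in cF_i$. This is the Rokhlin lemma of
Ornstein and Weiss (\cite{OW}; see also \cite{KL}, Chapter 4).

\item[(D)] If $(Y,\nu)$ is free and $D=D^{-1}\ni e$ is finite, there is a Borel
map $\chi\colon Y\to\{1,\dots,|D|\}$ with $\chi(\ga y)\ne\chi(y)$ almost
everywhere for all $\ga\in D\setminus\{e\}$ \cite{KST}.
\end{enumerate}

From now until Example \ref{ex}, {\it we assume that $\Ga$ has no non-trivial
finite normal subgroup}. By Dicman's lemma, a finite conjugacy class of elements
of finite order generates a finite group. Thus every element $g\ne e$ of finite
order has an infinite conjugacy class.

The first lemma corresponds to the passage to an ergodic subgroup in Section 5 of
\cite{RS}.

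\begin{lemma}\label{erg}
If $h(X)>0$, there is a closed invariant subgroup $N$ with $h(N)=h(X)$ on which
the action is ergodic and free for the Haar measure.
\end{lemma}

\begin{proof}
Let $N$ be the intersection of all closed normal invariant subgroups $N'$ with
$h(X/N')=0$. Countably many of them have the same intersection, so $h(X/N)=0$.
By (A), $h(N)=h(X)$.

Suppose that $N$ is not ergodic. By the Peter--Weyl theorem, some class of
non-trivial irreducible representations of $N$ has a finite $\Ga$-orbit. The
compact group $X$ acts continuously by conjugation on the discrete set of
classes, so its orbits are finite. Hence there is a non-empty finite set $\Pi$ of
non-trivial classes that is invariant under both $\Ga$ and $X$. Its common kernel
$N_1\ne N$ is invariant and normal in $X$. The metric
$\sum_{\pi\in\Pi}\|\pi(a)-\pi(b)\|$ on $N/N_1$ is $\Ga$-invariant, so
$h(N/N_1)=0$. Then $h(X/N_1)=0$ by (A), a contradiction.

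An ergodic system of positive entropy has finite stabilizers almost everywhere,
by a theorem of Weiss (cf.\ \cite{Me}). There are countably many finite
subgroups. One that occurs as the stabilizer with positive probability has only
finitely many conjugates, so it is trivial.
\end{proof}

\begin{lemma}\label{fol}
There is a F\o lner sequence $(F_n)$ such that $|gF_n\cap F_n|\le2|F_n|/n$ for
every $g\ne e$ of finite order.
\end{lemma}

\begin{proof}
Let $F$ be the $n$-th member of any F\o lner sequence and put $L=FF^{-1}$. We take
for $F_n$ a disjoint union $a_1F\cup\dots\cup a_nF$, which is at least as
invariant as $F$. Note that $ga_iF$ meets $a_jF$ only if $g\in a_jLa_i^{-1}$.

Suppose that $a_1,\dots,a_{k-1}$ have been chosen. Let $G_k$ be the finite set of
non-trivial elements of finite order in $\bigcup_{i,j<k}a_jLa_i^{-1}$. We require
that $a_kF$ miss the earlier translates, and that $G_k$ miss $a_kLa_k^{-1}$ and
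the sets $a_kLa_i^{-1}$ and $a_iLa_k^{-1}$ for $i<k$. This excludes finitely many
values of $a_k$, and finitely many cosets of centralizers of elements of $G_k$.
These centralizers have infinite index. By B.~H.~Neumann's lemma, finitely many
cosets of subgroups of infinite index do not cover $\Ga$, so $a_k$ exists.

For a given $g\ne e$ of finite order, all pairs $(i,j)$ with $g\in a_jLa_i^{-1}$
now have the same maximum $k$. Therefore $gF_n\cap F_n\subset ga_kF\cup a_kF$.
\end{proof}

The next lemma is a standard fact from the relative theory of Bernoulli shifts.

\begin{lemma}\label{ext}
Let $\kappa$ be an i.i.d.\ process, uniform on a set of $R$ symbols. Let $\zeta$
be stationary with $h(\kappa\mid\zeta)>\log R-\eps$. Then one can adjoin a
stationary $\tilde\kappa$, with the law of $\kappa$ and independent of $\zeta$,
such that $\PP(\kappa_e\ne\tilde\kappa_e)\le\sqrt\eps$.
\end{lemma}

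\begin{proof}
For $F$ far along a F\o lner sequence, the conditional law of $\kappa|_F$ given
$\zeta$ has mean Kullback--Leibler divergence at most $\eps|F|$ from the uniform
law. By Marton's inequality \cite{Ma}, a law at divergence $t$ from a product law
on $F$ can be coupled to it so that the expected proportion of disagreements is
at most $\sqrt{t/(2|F|)}$. Couple in this way given $\zeta$, and extend
$\tilde\kappa$ by independent uniform symbols outside $F$. Then $\tilde\kappa$ is
i.i.d.\ and independent of $\zeta$. By Jensen's inequality, the expected
proportion of disagreements in $F$ is at most $\sqrt\eps$.

Average the translates of the joint law by $\ga^{-1}$, $\ga\in F$, and take a
weak limit, using a compact model for $\zeta$. The limit is invariant. The laws
of $(\kappa,\zeta)$ and $(\tilde\kappa,\zeta)$ are unchanged.
\end{proof}

\section{Pliable measures}

In this section and the next, $(X,m)$ is ergodic and free, and $h(X)>0$. Using
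(B), we fix isomorphisms
$$\theta_j\colon(S_j^\Ga,\sigma_j^\Ga)\times Z_j\to(X,m),\qquad j\ge1,$$
where $Z_j$ has entropy less than $1/j$. Let $z_j\colon X\to Z_j$ be the
corresponding factor map.

For a stationary point $x$ of $X$, put
$$d_j(x)=\inf\E\,\rho(v',xv).$$
The infimum is over stationary triples $(x,v,v')$ such that $z_j(v)=z_j(v')$ and
each of $v,v'$ has law $m$ and is independent of $x$. The pair $(v,v')$ need not
be independent of $x$. The number $d_j(x)$ depends only on the law of $x$. We call
$x$, or its law, {\it pliable} if $\liminf_jd_j(x)=0$. Thus translation by a
pliable point almost preserves the fibres of a factor of small entropy.

\begin{lemma}\label{basic}
We have $d_j(x_2x_1)\le d_j(x_1)+d_j(x_2)$. Almost every ergodic component of a
pliable measure is pliable.
\end{lemma}

\begin{proof}
Choose admissible triples for $x_1$ and for $x_2$. Let $v$ have law $m$ and be
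independent of $(x_1,x_2)$. Draw $v'$ from its conditional law given $(x_1,v)$ in
the first triple. Given $(x_1,x_2)$, the law of $v'$ is $m$. So we may draw $v''$
from $(x_2,v')$ in the same way, using the second triple. The triple
$(x_2x_1,v,v'')$ is admissible, and
$\rho(v'',x_2x_1v)\le\rho(v'',x_2v')+\rho(v',x_1v)$.

For the second assertion, choose a triple within $1/j$ of the infimum for each
$j$. It remains admissible after conditioning on the invariant $\sigma$-algebra
of $x$. Now apply Fatou's lemma to the conditional expectations of $\rho(v',xv)$.
\end{proof}

Let $\theta(\om,z)$ be a measurable $X$-valued function of an i.i.d.\ process
$\om$ and an independent variable $z$. For every $\delta>0$ there are a finite set
$K\ni e$ and a function $\theta_K$ of $(\om|_K,z)$ with
$\E\rho(\theta,\theta_K)<\delta$. We call $\theta_K$ a {\it local
$\delta$-approximation} of $\theta$.

The following proposition supplies pliable points. Its proof raises a point to a
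slowly varying random power and then increases that power by one. A similar
combination of concentration and almost invariance proves the extreme amenability
of groups of measurable maps (cf.\ \cite{Gl}, \cite{Pe}).

\begin{proposition}\label{source}
Let $(S,\sigma)$ be a standard probability space. Let $\xi$ be a stationary
variable that determines a stationary variable $z$ and a stationary partition of
$\Ga$ into finite sets. Let $\om,\om'\in S^\Ga$ be stationary. Suppose that, given
$\xi$, the pairs $(\om|_T,\om'|_T)$ are independent as $T$ runs over the parts,
and that each of $\om|_T$ and $\om'|_T$ has law $\sigma^T$. Then for any
equivariant measurable $X$-valued function $\theta$, the point
$$x=\theta(\om',z)\,\theta(\om,z)^{-1}$$
satisfies $d_j(x)\to0$.
\end{proposition}

\begin{proof}
Fix $\delta>0$ and an integer $R>1/\delta$. Let $\theta_K$ be a local
$\delta/(2R)$-approximation of $\theta$. Let $K^+$ be the union of the parts that
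meet $K$.

\medskip\noindent{\bf Step 1:} We construct the random power. Attach new
independent uniform labels in $[0,1]$ to the elements of $\Ga$. For a finite set
$D$, let $c(\ga)$ be the element of $\ga D$ with the least label. Then
$\PP(c(\ga)=c(e))=|\ga D\cap D|/|\ga D\cup D|$. Since $K^+$ is finite, we can
choose $D$ so that $c$ is constant on $K^+$ with probability greater than
$1-\delta$.

Let $\kappa$ be an i.i.d.\ process, uniform on $\{0,\dots,R-1\}$ and independent
of everything so far. For $1\le s<R$, let $\om^s$ equal $\om'$ on each part $T$
such that $\kappa_{c(\ga)}\ge s$ for all $\ga\in T$, and let it equal $\om$ on the
other parts. Given $(\xi,c,\kappa)$, the law of $\om^s$ is $\sigma^\Ga$. So we can
define the stationary point
$$p=\prod_{s=1}^{R-1}\bigl(\theta(\om^s,z)\,\theta(\om,z)^{-1}\bigr).$$
Put $k=\kappa_{c(e)}$. If $c$ is constant on $K^+$, then $\om^s|_K=\om'|_K$ for
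$s\le k$, and $\om^s|_K=\om|_K$ for $s>k$. Using the local approximation twice for
each factor, we get
\begin{equation}\label{power}
\E\,\rho(p,x^k)<2\delta .
\end{equation}

\noindent{\bf Step 2:} Let $j$ be any integer with $|D|/\sqrt j<\delta$. Let $u$
have law $m$ and be independent of everything so far, and put $v=pu$. Then $v$ has
law $m$ and is independent of $x$. Put
$$\zeta=(x,c,u,z_j(v)).$$
The process $\kappa$ is independent of $(x,c,u)$, and $h(z_j(v))<1/j$. Hence
$h(\kappa\mid\zeta)>\log R-1/j$. Let $\tilde\kappa$ be given by Lemma \ref{ext}.

Let $\tilde\kappa+1$ be obtained by adding $1$ modulo $R$ at every site. The pairs
$(\zeta,\tilde\kappa+1)$ and $(\zeta,\tilde\kappa)$ have the same law. We can
therefore adjoin stationary variables $\kappa',p'$ such that
$$(\zeta,\tilde\kappa+1,\kappa',p')\quad\hbox{has the same law as}\quad
(\zeta,\tilde\kappa,\kappa,p).$$
Put $v'=p'u$. Then $(x,v')$ has the law of $(x,v)$. Moreover $z_j(v')$ equals the
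last coordinate of $\zeta$, which is $z_j(v)$. Thus $(x,v,v')$ is admissible.

Put $k'=\kappa'_{c(e)}$. Since $c(e)\in D$, the integers $k'$ and $k+1$ are equal
outside an event of probability at most $2|D|/\sqrt j+1/R<3\delta$. Also
(\ref{power}) holds for $(p',k')$. Hence
$\E\rho(v',xv)=\E\rho(p',xp)<7\delta$.
\end{proof}

\begin{corollary}\label{start}
Let $\om,\om',z$ be independent, where $\om,\om'$ have law $\sigma_j^\Ga$ and $z$
has the law of $Z_j$. Let $\mu_j$ be the law of
$x_j=\theta_j(\om',z)\theta_j(\om,z)^{-1}$. Then $\mu_j$ is ergodic,
$h(\mu_j)\ge h(X)-1/j$, and $d_i(x_j)\to0$ as $i\to\infty$.
\end{corollary}

\begin{proof}
The product of $Z_j$ with a Bernoulli shift is ergodic. Together with $(\om,z)$,
the point $x_j$ determines $\om'$. So
$h(x_j)\ge h(x_j\mid\om,z)=h(\om')\ge h(X)-1/j$. For the last assertion, apply
Proposition \ref{source} to the partition into singletons.
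\end{proof}

We now join orbits. Consider a stationary family of disjoint finite subsets of
$\Ga$, called {\it tiles}, which need not cover $\Ga$. If $\ga$ lies in a tile, we
call $\ga$ {\it tiled} and denote that tile by $T(\ga)$. Suppose that each tile
$T$ carries a point $b_T\in X$, where $g\in\Ga$ sends $(T,b_T)$ to $(gT,gb_T)$.

\begin{proposition}\label{glue}
Let $\mu$ be pliable and $\tau>0$. There is a finite set $K\ni e$ with the
following property. Let $\xi$ be a stationary variable that determines a family
$(T,b_T)$ as above, and suppose that
$$\PP(e\hbox{ is tiled and }b_{T(e)}\in A)\le\mu(A)$$
for all Borel sets $A\subset X$. Then one can adjoin a pliable point $x'$ such
that
$$\E\bigl[\rho(x',b_{T(e)})\,;\ e\hbox{ is tiled and }K\subset T(e)\bigr]<\tau .$$
If $h(X)=\infty$, almost every ergodic component of the law of $x'$ has infinite
entropy.
\end{proposition}

\begin{proof}
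Put $\delta=\tau/6$. Choose $j$ and an admissible triple $(x,v,v')$ such that $x$
has law $\mu$ and $\E\rho(v',xv)<\delta$. Write $\theta=\theta_j$,
$\sigma=\sigma_j$, $v=\theta(\eta,z)$ and $v'=\theta(\eta',z)$. Let
$\Lambda_{x,z}$ be the conditional law of $(\eta,\eta')$ given $(x,z)$, chosen
equivariantly. Each of $v,v'$ is independent of $x$. Hence $x$ and $z$ are
independent, and both marginals of $\Lambda_{x,z}$ equal $\sigma^\Ga$ almost
surely. Let $\theta_K$ be a local $\delta$-approximation of $\theta$.

Given the family $(T,b_T)$, take a copy of $z$ independent of $\xi$. For each tile
$T$, independently, draw $(\eta^T,\eta'^T)$ from $\Lambda_{b_T,z}$. The hypothesis
on $b_{T(e)}$ and stationarity ensure that these laws are almost surely defined
and have marginals $\sigma^\Ga$. Let $(\om,\om')$ agree with $(\eta^T,\eta'^T)$ on
$T$. At untiled sites, let $\om_\ga=\om'_\ga$ be independent symbols of law
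$\sigma$. Finally, fix $0<q<\delta/|K|$ with $q<1$. Replace each $\om'_\ga$,
independently with probability $q$, by a fresh symbol of law $\sigma$. By
Proposition \ref{source},
$$x'=\theta(\om',z)\,\theta(\om,z)^{-1}$$
is pliable.

Write $T=T(e)$. On the event that $e$ is tiled, the law of
$(b_T,\eta^T,\eta'^T,z)$ is dominated by that of $(x,\eta,\eta',z)$. So the
distance from $b_T$ to $\theta(\eta'^T,z)\theta(\eta^T,z)^{-1}$ has integral less
than $\delta$ over this event. If $K\subset T$ and no symbol in $K$ was replaced,
then $(\om,\om')$ and $(\eta^T,\eta'^T)$ agree on $K$. Four uses of the local
approximation cost $4\delta$, and replacements in $K$ cost $\delta$. This proves
the inequality.

The replacements are driven by an independent Bernoulli shift. So an ergodic
component of the whole system is the product of that shift with a component of
the system before the replacements. In almost every component, $x'$ together with
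$(\om,z)$ determines $\om'$. Condition on the earlier system and on the set of
replaced sites. We obtain $h(x')\ge qH(\sigma)$ in the component, where
$H(\sigma)$ is the entropy of $(S_j^\Ga,\sigma^\Ga)$. If $h(X)=\infty$, then
$H(\sigma)=\infty$.
\end{proof}

\section{Joinings and codes}

Let $(Y,\nu)$ be free and ergodic, and suppose that $h(\nu)<h(X)$ or
$h(X)=\infty$. We may take $Y$ to be a compact metric space with a continuous
action. Let $J$ be the compact metrizable space of invariant probability measures
on $Y\times X$ with first marginal $\nu$. Let $\A\subset J$ consist of the ergodic
measures whose second marginal $\mu$ is pliable and satisfies
$$h(\mu)>h(\nu)\ \hbox{ if }h(X)<\infty,\qquad
h(\mu)=\infty\ \hbox{ if }h(X)=\infty .$$
For large $j$, almost every ergodic component of $\nu\times\mu_j$ lies in $\A$, by
Corollary \ref{start}. Thus $\A$ is not empty.

We show that a member of $\A$ can be perturbed, within $\A$, to an approximate
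isomorphism. The code is chosen at random, as in Shannon's coding theorem. The
way in which independent labels are imitated inside $Y$ comes from Ab\'ert and
Weiss \cite{AW}.

\begin{proposition}\label{code}
Let $\lam\in\A$, let $Q$ be a finite Borel partition of $Y$, and let $0<\beta<1$.
Let $\mathcal F$ be a finite set of functions $f(y,x)=1_A(y)g(x)$, where $A\in Q$
and $g\colon X\to[0,1]$ is Lipschitz. Then there are $\lam'\in\A$ and Borel maps
$\phi\colon Y\to X$ and $\psi\colon X\to Q$ such that
\begin{enumerate}
\item[(1)] $|\int f\,d\lam'-\int f\,d\lam|<\beta$ for all $f\in\mathcal F$;
\item[(2)] $\int\rho(x,\phi(y))\,d\lam'<2\beta$;
\item[(3)] $\lam'\{(y,x)\mid\psi(x)\ne Q(y)\}<\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu$ be the second marginal of $\lam$. If $h(X)<\infty$, refine $Q$ so that
it is a generator. Put $h_0=h(\nu,Q)$. Choose a finite partition $P$ of $X$, whose
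atoms have $\mu$-null boundaries, with $h_1=h(\mu,P)>h_0$. Fix $0<a<\log2$ with
$h_0+6a\le h_1$. Fix $r>0$ such that
\begin{equation}\label{ball}
\sum_{k\le2rN}\binom Nk|P|^k\le\exp(aN)\qquad\hbox{for all }N\ge1 .
\end{equation}
Let $B$ be an i.i.d.\ $\{0,1\}$-valued process of entropy $a$. Its purpose is to
keep the entropy above $h(\nu)$. The construction depends on a small number
$\tau>0$. We write $o(1)$ for quantities that tend to $0$ with $\tau$ while the
data above stay fixed.

\medskip\noindent{\bf Step 1:} We choose the shapes. Let $K$ be given by
Proposition \ref{glue} for $\mu$ and $\tau$. Apply (C), with $\eps=\tau/|K|$, to
the sequence of Lemma \ref{fol}. Take $F_1,\dots,F_l$ so far along that each
$F=F_i$, with $N=|F|$, has the following properties.
\begin{enumerate}
\item[(i)] $\ga K\subset F$ for all but $\tau N$ elements $\ga\in F$.
\item[(ii)] $|gF\cap F|\le rN$ for all $g\ne e$ of finite order.
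\item[(iii)] For $f\in\mathcal F$, the average of $f(\ga^{-1}y,\ga^{-1}x)$ over
$\ga\in F$ is within $\tau$ of $\int f\,d\lam$ in $L^1(\lam)$.
\item[(iv)] Each of the following sets of names on $F$ has probability greater
than $1-\tau$: the $Q$-names of $\nu$-measure at least $\exp(-(h_0+a)N)$; the
values of $B|_F$ of probability at least $\exp(-2aN)$; the $P$-names of
$\mu$-measure at most $\exp(-(h_1-a)N)$. We call these names {\it typical}.
\item[(v)] $3N^5\exp(-aN)<\tau/l$.
\end{enumerate}

\noindent{\bf Step 2:} We construct tiles and a code. Apply (C) to the Bernoulli
shift on $[0,1]^\Ga$. By approximation, we may assume that whether $(e,i)$ is
chosen depends on finitely many coordinates. Then the set of chosen pairs with
$cF_i\cap K\ne\emptyset$ depends only on the coordinates in a finite set $D$.

Let $y$ have law $\nu$. By (D), there is a Borel map $\chi$ on $Y$ with finitely
many values such that the values $\chi(\ga^{-1}y)$, $\ga\in D$, are distinct. For
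each value $k$ of $\chi$, let $U_k$ be uniform on $[0,1]$. These variables are
independent of each other and of $y$, and $\Ga$ acts trivially on them. Choose
pairs by applying the above rule to the stationary process
$(U_{\chi(\ga^{-1}y)})_\ga$. Given $y$, this process is i.i.d.\ on $D$. Hence
$\E|n(e)-1|<\tau/|K|$ still holds, and
\begin{equation}\label{ind}
\hbox{the set of chosen pairs with }cF_i\cap K\ne\emptyset
\hbox{ is independent of }y .
\end{equation}
The {\it tile} of a chosen pair $(c,i)$ is $\{\ga\in cF_i\mid n(\ga)=1\}$.

Take $B$ independent of $(y,U)$. Independently of all this, {\it mark} each pair
$(c,i)$ independently with probability $\beta$. For $F=F_i$, let $\chi_i$ be given
by (D) for the set $FF^{-1}FF^{-1}$, so that $\chi_i$ has at most $N^4$ values.
The {\it message} at $(c,i)$ consists of
\begin{itemize}
\item the type $i$ and the colour $\chi_i(c^{-1}y)$;
\item the $Q$-name of $c^{-1}y$ on $F_i$;
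\item the word $(B_{c\ga})_{\ga\in F_i}$ if $(c,i)$ is marked, and a blank
otherwise.
\end{itemize}
For every possible message $w$, independently of each other and of everything so
far, draw a {\it codeword} $b_w\in X$. Its law is that of $x$ under $\lam$, given
that $y$ has the $Q$-name on $F_i$ recorded in $w$. Let $C$ consist of $U$ and all
the codewords. The group acts trivially on $C$.

If $T$ is the tile of $(c,i)$ and $w$ is the message there, put $b_T=cb_w$.
Condition on the event that $e$ lies in the tile of a given pair $(c,i)$. By
(\ref{ind}), the $Q$-name in $w$ and the codeword $b_w$ then have the same joint
law as the $Q$-name of $y$ on $F_i$ and the point $x$ under $\lam$. In particular
$cb_w$ has law $\mu$. Thus Proposition \ref{glue} applies and gives a pliable
point $x'$.

\medskip\noindent{\bf Step 3:} We estimate the errors. Except with probability
$\tau$, we have $n(\ga)=1$ for all $\ga\in K$. By (i), the probability that some
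chosen $cF_i$ contains $e$ but not $K$ is at most $\tau\,\E n(e)$. So, with
probability $1-o(1)$, the site $e$ is tiled and $K\subset T(e)$.

Write $T=T(e)$, and let $cF$ be the chosen translate that contains it.
Expectations involving $T$ are taken over the event that $e$ is tiled. Then
\begin{equation}\label{err}
\E\,\rho(x',b_T)=o(1),\qquad
\E\,\frac{|cF\setminus T|}{|F|}\le\E[n(e);\,n(e)\ge2]=o(1).
\end{equation}
The second estimate is mass transport: each site of $T$ sends $1/|F|$ to each site
of $cF\setminus T$.

Let $f\in\mathcal F$. By (iii) and the end of Step 2, the average of
$f(\ga^{-1}y,\ga^{-1}b_T)$ over $\ga\in cF$ is within $o(1)$ of $\int f\,d\lam$ in
mean. By (\ref{err}) and mass transport, the same holds for the average of
$f(\ga^{-1}y,\ga^{-1}x')$ over $\ga\in T$. Let $\mathcal I$ be the invariant
$\sigma$-algebra of the whole system. Averaging over tiles does not change
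conditional expectations given $\mathcal I$. Hence
\begin{equation}\label{emp}
\E\,\Bigl|\E\bigl(f(y,x')\mid\mathcal I\bigr)-\int f\,d\lam\Bigr|=o(1).
\end{equation}

Put $t(\ga)=P(\ga^{-1}b_{T(\ga)})$ if $\ga$ is tiled, and let $t(\ga)$ be a fixed
atom otherwise. The law of $b_{T(e)}$ is dominated by $\mu$, and the atoms of $P$
have $\mu$-null boundaries. Therefore (\ref{err}) gives
\begin{equation}\label{name}
\PP\bigl(t(e)\ne P(x')\bigr)=o(1).
\end{equation}

\noindent{\bf Step 4:} We show that codewords rarely appear in $t$ at wrong
places. For a message $w$ of type $i$, let $s_w$ be the $P$-name of $b_w$ on
$F_i$. A {\it match} is a triple $(c,i,w)$ such that $s_w$ and the names in $w$
are typical, and
$$s_w(\ga)=t(c\ga)\quad\hbox{for all but at most }r|F_i|\hbox{ elements }
\ga\in F_i.$$
The match is {\it false} unless $(c,i)$ is chosen and has message $w$. We claim
that
\begin{equation}\label{false}
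\PP(\hbox{there is a false match with }e\in cF_i)<\tau .
\end{equation}

Condition on $y,U,B$ and the marks. This fixes the tiles and their messages, and
leaves the codewords independent. Fix $(c,i)$, and write $F=F_i$ and $N=|F|$. Call
a message of type $i$ {\it used} if it belongs to a tile that meets $cF$.

The codewords of unused messages are independent of $t|_{cF}$. Given $t|_{cF}$, a
match requires $s_w$ to lie in a fixed set $W$ of typical names, and
$|W|\le\exp(aN)$ by (\ref{ball}). Thus $\mu(W)\le\exp((2a-h_1)N)$. The sum, over
the typical $Q$-names, of the conditional $\lam$-probabilities of $W$ is at most
$\exp((h_0+a)N)\mu(W)$. There are at most $2N^4\exp(2aN)$ choices for the rest of
the message. Hence an unused message matches at $(c,i)$ with probability at most
$$2N^4\exp((h_0+5a-h_1)N)\le2N^4\exp(-aN).$$

Now let $w$ be used. If $c'F$ and $c''F$ both meet $cF$, then
$c'^{-1}c''\in FF^{-1}FF^{-1}$. Because of the colours, $w$ therefore belongs to
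only one tile $T'\subset c'F$ that meets $cF$. A false match requires
$g=c'^{-1}c\ne e$. Condition on all the other codewords. If $c\ga\notin T'$, then
$t(c\ga)$ is now a known symbol. If $c\ga\in T'$, then $g\ga\in F$ and
$t(c\ga)=s_w(g\ga)$.

If $g$ has finite order, the second case occurs for at most $rN$ elements $\ga$,
by (ii). So a matching $s_w$ differs from a known word in at most $2rN$ places. If
$g$ has infinite order, each chain $\ga,g\ga,g^2\ga,\dots$ reaches an element of
$F$ of the first kind. So a matching $s_w$ is determined by the set where
$s_w(\ga)\ne t(c\ga)$ and by its values on that set. In both cases (\ref{ball})
leaves at most $\exp(aN)$ possibilities for $s_w$. The probability of a false
match with this $w$ is thus at most $\exp((h_0+3a-h_1)N)\le\exp(-aN)$.

At most $N$ messages are used, and there are $N$ elements $c$ with $e\in cF$. Now
(\ref{false}) follows from (v).

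\medskip\noindent{\bf Step 5:} We decode. Put $B'_\ga=B_\ga$ if $\ga$ lies in the
tile of a marked pair, and $B'_\ga=0$ otherwise. Put $V=(Q(y),B'_e)$. Take two
copies of the whole system, conditionally independent given $(x',C)$, and
distinguish them by subscripts. By (\ref{name}),
$\PP(t_1(e)\ne t_2(e))=o(1)$.

With probability $1-o(1)$, the site $e$ is tiled in both copies. Let $T$ be its
tile in the second copy, with pair $(c,i)$ and message $w$. By (iv), $s_w$ and the
names in $w$ are typical with probability $1-o(1)$. The number of $\ga\in F_i$
with $s_w(\ga)\ne t_1(c\ga)$ is at most
$$|cF_i\setminus T|+|\{\ga\in T\mid t_1(\ga)\ne t_2(\ga)\}|.$$
After division by $|F_i|$, this has expectation $o(1)$, by (\ref{err}) and mass
transport. So $(c,i,w)$ is a match in the first copy with probability $1-o(1)$. By
(\ref{false}), with probability $1-o(1)$ it is a match that is not false. In that
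case $e$ has the same pair and the same message in both copies, and $V_1=V_2$.

Thus $\PP(V_1\ne V_2)=o(1)$. It follows that $V$ equals its most likely value
given $(x',C)$ with probability $1-o(1)$.

\medskip\noindent{\bf Step 6:} We pass to an ergodic component of the whole
system. In almost every component, $C$ is constant. Also $y$, $B$ and the marks
keep their joint law, because that law is ergodic. The law of $x'$ is pliable by
Lemma \ref{basic}, and it has infinite entropy if $h(X)=\infty$. By Markov's
inequality, (\ref{err}), (\ref{emp}) and Step 5, we can choose such a component
with the following further properties:
\begin{itemize}
\item $e$ is tiled with probability $1-o(1)$, and $\E\rho(x',b_{T(e)})=o(1)$;
\item $\E f(y,x')=\int f\,d\lam+o(1)$ for $f\in\mathcal F$;
\item $V$ agrees with a function of $x'$ with probability $1-o(1)$.
\end{itemize}
Let $\lam'$ be the law of $(y,x')$ in this component. For small $\tau$ it
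satisfies (1) and (3).

The tiles are now functions of $y$. Let $\phi(y)$ be the value that $b_{T(e)}$
would have if no pair were marked, and let $\phi(y)$ be the identity if $e$ is not
tiled. The site $e$ lies in a marked tile with probability $\beta-o(1)$. This
gives (2).

It remains to check the entropy when $h(X)<\infty$. In this case $Q$ is a
generator, so the translates of $V$ generate the factor $(y,B')$. Conditioning on
the marks gives $h(B'\mid y)\ge a\beta-o(1)$. By Fano's inequality,
$$h(x')\ge h(y,B')-H(V\mid x')\ge h(\nu)+a\beta-o(1).$$
Hence $\lam'\in\A$ for small $\tau$.
\end{proof}

\section{Compact groups}

\begin{theorem}\label{main}
Let $\Ga$ be a countably infinite amenable group with no non-trivial finite normal
subgroup, acting by automorphisms on a compact metrizable group $X$. Let $(Y,\nu)$
be a free ergodic $\Ga$-system. If $h(\nu)<h(X)$ or $h(X)=\infty$, then $(Y,\nu)$
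is isomorphic to $(X,\mu)$ for some invariant probability measure $\mu$.
\end{theorem}

\begin{proof}
By Lemma \ref{erg}, we may assume that $(X,m)$ is ergodic and free. The closure
$\overline\A$ of $\A$ in $J$ is a non-empty compact metrizable space. Let $(Q_n)$
be an increasing sequence of finite partitions that generates the Borel sets of
$Y$. Let $O_n$ be the set of $\lam\in J$ for which there are a Borel map
$\phi\colon Y\to X$ and continuous functions $g_A$ on $X$, $A\in Q_n$, with
$$\int\rho(x,\phi(y))\,d\lam<\frac1n,\qquad
\sum_{A\in Q_n}\int|1_A(y)-g_A(x)|\,d\lam<\frac1n .$$
Since the first marginal is fixed, these integrals are continuous in $\lam$. So
$O_n$ is open. The integrals of the functions $1_A(y)g(x)$ in Proposition
\ref{code} define the topology of $J$. That proposition, together with the
approximation of indicator functions on $X$ by continuous functions, shows that
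$O_n\cap\A$ is dense in $\overline\A$.

By Baire's theorem, $\overline\A\cap\bigcap_nO_n$ is a dense $G_\delta$ subset of
$\overline\A$. Let $\lam$ belong to it. Modulo $\lam$-null sets, $x$ is a
measurable function of $y$, and every atom of every $Q_n$ is measurable with
respect to $x$. As $\lam$ is invariant, it is the graph of an isomorphism from
$(Y,\nu)$ onto $(X,\mu)$, where $\mu$ is its second marginal.
\end{proof}

We next determine when the measures can have full support. We use the theorem of
Kawada and It\^o \cite{KI}, which underlies the compact case of the shifted
convolution property of \cite{RS}: if the support of a probability measure on a
compact group contains the identity, then its convolution powers converge to the
Haar measure of the closed subgroup generated by the support.

\begin{theorem}\label{full}
Let $\Ga$ and $X$ be as in Theorem \ref{main}, with $h(X)>0$. The action is fully
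universal if and only if it has CPE. In that case the measure $\mu$ in Theorem
\ref{main} can be chosen with full support and arbitrarily close to $m$ in the
weak* topology.
\end{theorem}

\begin{proof}
Suppose that some invariant measure $\mu$ of full support is isomorphic to a
Bernoulli shift. Multiplication is a factor map from $(X,\mu)\times(X,m)$ onto
$(X,m)$. The Pinsker algebra of a product is the product of the Pinsker algebras
\cite{GTW}. So if $f\in L^2(m)$ is measurable for the Pinsker algebra, its
translate $f(x\,\cdot)$ is the same for $\mu$-almost all $x$. By continuity of
translation it is the same for all $x\in X$, and $f$ is constant. Thus full
universality implies CPE.

Conversely, suppose that the action has CPE. Then $(X,m)$ is weakly mixing, and it
is free by the proof of Lemma \ref{erg}. So Sections 3 and 4 apply to $X$ itself.

\medskip\noindent{\bf Step 1:} We approximate $m$. The support of the measure
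$\mu_j$ of Corollary \ref{start} is invariant. It contains the identity, because
$\theta_j(\om,z)$ and $\theta_j(\om',z)$ are independent and identically
distributed given $z$. Let $H_j$ be the closed subgroup generated by the supports
of $\mu_1,\dots,\mu_j$, and let $H$ be the closure of $\bigcup_jH_j$. Almost
surely $H\theta_j(\om',z)=H\theta_j(\om,z)$, so this coset is a function of $z$.
The factor $H\backslash X$ therefore has entropy less than $1/j$ for all $j$, and
hence $H=X$. Consequently the Haar measures of the groups $H_j$ converge to $m$.

As $k\to\infty$, the measure $(\mu_1*\dots*\mu_j)^{*k}$ converges to the Haar
measure of $H_j$. It is a factor of a product of weakly mixing systems, so it is
ergodic. It is pliable by Corollary \ref{start} and Lemma \ref{basic}. Its entropy
is at least $h(\mu_j)$, as we see by conditioning on all factors of the product
except the last. Thus $\A$ has members whose second marginals are arbitrarily
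close to $m$. By the proof of Theorem \ref{main}, the graphs of isomorphisms are
dense in $\overline\A$. So the same is true of these graphs.

\medskip\noindent{\bf Step 2:} Let $W\subset X$ be non-empty and open. The
condition $\lam(Y\times W)>0$ is open in $J$. We show that it is dense in
$\overline\A$. Let $(y,x)$ have law $\lam\in\A$, and let $x_0$ lie in the support
of the law of $x$. Apply Step 1 to a Bernoulli shift $S^\Ga$ of small entropy with
$S$ finite. We get an equivariant map $\theta\colon S^\Ga\to X$ whose law is so
close to $m$ that its support $\Sigma$ satisfies
$\Sigma\Sigma^{-1}\cap Wx_0^{-1}\ne\emptyset$.

Take $\om\in S^\Ga$ independent of $(y,x)$. Obtain $\om'$ by redrawing each symbol
independently with probability $q>0$, and put $p=\theta(\om')\theta(\om)^{-1}$.
The law of $(y,px)$ is ergodic, and $h(px)\ge h(px\mid p)=h(x)$. By Proposition
\ref{source} and Lemma \ref{basic}, $px$ is pliable. So this law lies in $\A$, and
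it tends to $\lam$ as $q\to0$.

Let $A,A'\subset S^\Ga$ have positive measure. There are two cylinders over a
common finite set $K$ in which $A$ and $A'$, respectively, have conditional measure
greater than $1/2$. With positive probability, $\om$ lies in the first and $\om'$
in the second. Given this event, each process is still i.i.d.\ outside $K$. Hence
$\PP(\om\in A,\ \om'\in A')>0$. It follows that the law of $p$ has support
$\Sigma\Sigma^{-1}$, and therefore $\PP(px\in W)>0$.

Let $W$ run through a countable base of $X$. Intersecting these dense open sets
with the sets $O_n$ completes the proof.
\end{proof}

We record two consequences of Theorem \ref{main}.

\begin{corollary}
Let $\Ga$ and $X$ be as in Theorem \ref{main}. Every $s\in[0,h(X)]$ is the entropy
of an ergodic invariant measure on $X$. If $0<s<h(X)$, this measure can be chosen
isomorphic to a Bernoulli shift.
\end{corollary}

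\begin{proof}
For $0<s<h(X)$, embed a Bernoulli shift of entropy $s$. For the end points, use
the point mass at the identity and Lemma \ref{erg}.
\end{proof}

\begin{corollary}
Let $f$ be a non-zero element of $\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, and let $X_f$
be the dual group of $\Z[u_1^{\pm1},\dots,u_d^{\pm1}]/(f)$. Every free ergodic
$\Z^d$-system whose entropy is less than the logarithmic Mahler measure of $f$
embeds in $X_f$.
\end{corollary}

\begin{proof}
By \cite{LSW}, $h(X_f)$ is the logarithmic Mahler measure of $f$.
\end{proof}

This applies, for instance, to $f=3-u_1-u_1^{-1}-u_2-u_2^{-1}$. Here $f$ vanishes
on a curve in the torus, and $X_f$ has positive entropy but no non-zero summable
homoclinic point (cf.\ \cite{LSV}).

\begin{example}\label{ex}
The hypothesis on $\Ga$ in Theorem \ref{main} is necessary. Let $N$ be a
non-trivial finite normal subgroup of a countably infinite amenable group $\Ga$,
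and let $\Ga$ act on $X=(\Z/2\Z)^{\Ga/N}$ by shifts. Then $h(X)=(\log2)/|N|>0$.
Since $N$ acts trivially, no free system embeds in $X$. In particular, no
non-trivial Bernoulli shift of smaller entropy does. Thus all actions of $\Ga$ by
automorphisms of compact metrizable groups are universal if and only if $\Ga$ has
no non-trivial finite normal subgroup.

The inequality $h(\nu)<h(X)$ must also be strict when $h(X)$ is finite, since the
Haar measure is the only invariant measure of entropy $\log2$ on $(\Z/2\Z)^\Ga$.
\end{example}

\begin{thebibliography}{GTW}

\bibitem[AW]{AW} M. Ab\'ert and B. Weiss, Bernoulli actions are weakly contained
in any free action, Ergodic Theory Dynam. Systems 33 (2013).

\bibitem[Au]{Au} T. Austin, Measure concentration and the weak Pinsker property,
Publ. Math. IH\'ES 128 (2018).

\bibitem[Bu]{Bu} D. Burguet, Topological and almost Borel universality for systems
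with the weak specification property, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[BR]{BR} R. Burton and A. Rothstein, Isomorphism theorems in ergodic
theory, Technical report, Oregon State University, 1977.

\bibitem[CM]{CM} N. Chandgotia and T. Meyerovitch, Borel subsystems and ergodic
universality for compact $\Z^d$-systems via specification and beyond, Proc. London
Math. Soc. 123 (2021).

\bibitem[CL]{CL} N.-P. Chung and H. Li, Homoclinic groups, IE groups, and
expansive algebraic actions, Invent. Math. 199 (2015).

\bibitem[DP]{DP} A. I. Danilenko and K. K. Park, Generators and Bernoullian
factors for amenable actions and cocycles on their orbits, Ergodic Theory Dynam.
Systems 22 (2002).

\bibitem[Da]{Da} M. Dateyama, The almost weak specification property for ergodic
group automorphisms of abelian groups, J. Math. Soc. Japan 42 (1990).

\bibitem[De]{De} C. Deninger, Fuglede--Kadison determinants and entropy for
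actions of discrete amenable groups, J. Amer. Math. Soc. 19 (2006).

\bibitem[Gl]{Gl} E. Glasner, On minimal actions of Polish groups, Topology Appl.
85 (1998).

\bibitem[GTW]{GTW} E. Glasner, J.-P. Thouvenot and B. Weiss, Entropy theory
without a past, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem[KI]{KI} Y. Kawada and K. It\^o, On the probability distribution on a
compact group I, Proc. Phys.-Math. Soc. Japan 22 (1940).

\bibitem[KST]{KST} A. S. Kechris, S. Solecki and S. Todorcevic, Borel chromatic
numbers, Adv. Math. 141 (1999).

\bibitem[KL]{KL} D. Kerr and H. Li, Ergodic Theory: Independence and Dichotomies,
Springer, 2016.

\bibitem[Kie]{Ki} J. C. Kieffer, A generalized Shannon--McMillan theorem for the
action of an amenable group on a probability space, Ann. Probab. 3 (1975).

\bibitem[Kr]{Kr} W. Krieger, On entropy and generators of measure-preserving
transformations, Trans. Amer. Math. Soc. 149 (1970).

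\bibitem[Li]{Li} H. Li, Compact group automorphisms, addition formulas and
Fuglede--Kadison determinants, Ann. of Math. 176 (2012).

\bibitem[LS]{LS} D. Lind and K. Schmidt, Homoclinic points of algebraic
$\Z^d$-actions, J. Amer. Math. Soc. 12 (1999).

\bibitem[LSV]{LSV} D. Lind, K. Schmidt and E. Verbitskiy, Homoclinic points,
atoral polynomials, and periodic points of algebraic $\Z^d$-actions, Ergodic
Theory Dynam. Systems 33 (2013).

\bibitem[LSW]{LSW} D. Lind, K. Schmidt and T. Ward, Mahler measure and entropy for
commuting automorphisms of compact groups, Invent. Math. 101 (1990).

\bibitem[LT]{LT} D. Lind and J.-P. Thouvenot, Measure-preserving homeomorphisms of
the torus represent all finite entropy ergodic transformations, Math. Systems
Theory 11 (1977/78).

\bibitem[Ma]{Ma} K. Marton, Bounding $\bar d$-distance by informational
divergence: a method to prove measure concentration, Ann. Probab. 24 (1996).

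\bibitem[Me]{Me} T. Meyerovitch, Positive sofic entropy implies finite stabilizer,
Entropy 18 (2016).

\bibitem[OW]{OW} D. S. Ornstein and B. Weiss, Entropy and isomorphism theorems for
actions of amenable groups, J. Analyse Math. 48 (1987).

\bibitem[Pe]{Pe} V. Pestov, Ramsey--Milman phenomenon, Urysohn metric spaces, and
extremely amenable groups, Israel J. Math. 127 (2002).

\bibitem[QS]{QS} A. Quas and T. Soo, Ergodic universality of some topological
dynamical systems, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[RS]{RS} C. R. E. Raja and R. Shah, Distal actions and shifted convolution
property, arXiv:0806.1820.

\bibitem[Se]{Se} B. Seward, Krieger's finite generator theorem for actions of
countable groups I, Invent. Math. 215 (2019).

\end{thebibliography}

\end{document}
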